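\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem~\ref{gap}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\vol}{vol}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{A gap above one for the dimension of limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected limit set that cannot be separated by two points
has Hausdorff dimension at least $1+\epsilon_0$, where $\epsilon_0>0$ is a
universal constant. This holds for convex cocompact groups on all proper
$\CAT$ spaces, and for geometrically finite groups on pinched Hadamard
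manifolds of every dimension. Conformal dimension has no such gap. The
proof rests on a coarse version of Thurston's estimate for the growth rate
of a branched hyperbolic surface.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

A connected limit set with more than one point has Hausdorff dimension at
least $1$. The convex cocompact groups that attain this value preserve a
hyperbolic plane, by the theorem of Bowen \cite{Bowen} and its extensions
\cite{BK,Kapovich}. Groups of smaller dimension are studied in
\cite{LW,Hou}. Our subject is the range just above $1$.

Canary, Minsky and Taylor \cite{CMT} showed that among hyperbolizable
$3$-manifolds with incompressible boundary, only the generalized books of
$I$-bundles have limit sets of dimension arbitrarily close to $1$. Mackay
\cite{Mackay} showed that if the boundary of a one-ended hyperbolic group
has no local cut points, then even its conformal dimension exceeds $1$.
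In both theorems the excess depends on the group. In the second it must:
Bourdon \cite{Bourdon2} found groups with Menger curve boundary whose
conformal dimensions tend to $1$.

The problem is whether the Hausdorff dimension of such limit sets stays a
definite distance from $1$. For a limit set in the $2$-sphere that is the
residual set of a packing by round disks, it does, by a theorem of Larman
\cite{Larman}. Douba, Sambarino and Vargas Pallete conjecture that the
infimum over acylindrical hyperbolic $3$-manifolds is the dimension of the
Apollonian gasket \cite[Conjecture 5.1]{DSV}. In higher dimensions, or in
variable curvature, we know of no earlier bound that is independent of the
group. We will give one that is independent of the space as well.

Let $\Gamma$ be a discrete group of isometries of a proper $\CAT$ space
$X$, with limit set $\Lambda$. The \emph{hull} $Z$ is the union of the
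geodesic lines with both ends in $\Lambda$. The group is \emph{convex
cocompact} if $Z/\Gamma$ is compact. When $X$ is a Hadamard manifold with
curvature between $-1$ and some negative lower bound, we also allow groups
that are \emph{geometrically finite} in the sense of \cite{Bowditch1}.
In both cases the critical exponent $\delta$ of $\Gamma$ equals the
Hausdorff dimension of $\Lambda$ in the visual metrics
\cite{Bourdon1,Paulin}. A \emph{cut pair} is a pair of points of $\Lambda$
whose complement in $\Lambda$ is disconnected.

\begin{theorem}[Gap above one]\label{gap}
There is a universal constant $\epsilon_0>0$ with the following property.
Let $\Gamma$ be a non-elementary group that is convex cocompact on a proper
$\CAT$ space, or geometrically finite on a pinched Hadamard manifold of
curvature at most $-1$. If $\Lambda$ is connected and has no cut pair, then
$\delta\ge 1+\epsilon_0$.
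\end{theorem}

In particular, Sierpi\'nski carpets and Menger curves that are limit sets
of geometrically finite groups in $\hy^n$ have dimension at least
$1+\epsilon_0$, whatever $n$ may be. The books of $I$-bundles show that cut
pairs have to be excluded. We do not compute $\epsilon_0$, and the value
that the proof yields is far too small to decide the conjecture of
\cite{DSV}.

\begin{corollary}[Small limit sets split]\label{split}
Let $\Gamma$ be an infinite convex cocompact group on a proper $\CAT$
space, with $\delta<1+\epsilon_0$. Then $\Gamma$ splits over a finite or
two-ended subgroup, or is virtually a closed surface group. If $\Gamma$ is
torsion-free, its boundary has conformal dimension at most $1$.
\end{corollary}

\begin{corollary}[Conformal dimension is not approached]\label{notapproached}
There are groups with Menger curve boundary, acting properly and
cocompactly on $\CAT$ spaces, whose conformal dimension is strictly less
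than the infimum of $\delta$ over all their convex cocompact actions on
proper $\CAT$ spaces.
\end{corollary}

The idea comes from Thurston's bound on the length of the window frame
\cite[\S1]{Thurston}. On a branched hyperbolic surface a geodesic has a
choice to make whenever it meets the branch locus. By averaging over base
points, Thurston shows that the exponent of growth exceeds $1$ by an amount
proportional to the length of the branch locus divided by the area. He then
uses the growth of $\hy^3$ to bound that length from above.

We use the estimate where the length is bounded from below. A good case to
keep in mind is a building made of copies of a hyperbolic polygon, with
three copies along each edge. A random geodesic crosses edges at the rate
$\text{perimeter}/(\pi\cdot\text{area})$ and makes a binary choice each
time (compare \cite{LL}). A hyperbolic polygon has more perimeter than
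area, so the exponent is at least $1+(\log 2)/\pi$, however large the
polygon is. To get an exponent near $1$, the branch locus must be too short
to cut the surface into disks. Some curve then misses it, and that curve
splits the group.

A general group comes with no branched surface, so we work in the hull. In
\S\ref{area} the average over a net takes the place of area. The branch
locus is replaced by the set of points from which $\Lambda$ does not look
like a circle. There are then two things to prove. In \S\ref{growth} we
show that if $\delta$ is close to $1$, a definite fraction of the net lies
very far from this set. In \S\ref{flat} we show that this is impossible
unless an entire geodesic line avoids the set, and that the ends of such a
line form a cut pair.

The first step uses a counting of scales in the manner of Jones
\cite{Jones} and Bishop and Jones \cite{BJ}. The second adapts the mass
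transport proof that dense invariant percolation on a non-amenable graph
has infinite clusters \cite{BLPS}.

\section{Area without a surface}\label{area}

From now on $\Gamma$ is a group of one of the two kinds in Theorem
\ref{gap}, and $\Lambda$ is connected. Thus $\delta\ge1$, and we may assume
$\delta\le2$. The constants implied by $\lesssim$ and $\asymp$, and those
called $C_1,C_2,C_3$, are universal.

Gromov products extend continuously to $X\cup\partial X$, and by \cite{NS}
\begin{equation}\label{hyp}
(p|q)_x\ \ge\ \min\{(p|o)_x,(o|q)_x\}-\log 2 .
\end{equation}
The visual metric at $x$ is $\rho_x(a,b)=e^{-(a|b)_x}$. Its open balls in
$\Lambda$ are written $B_x(a,r)$. For $a\in\Lambda$ put
$$j_{x,y}(a)=e^{2(y|a)_x-d(x,y)}=e^{d(x,y)-2(x|a)_y},$$
a number between $e^{-d(x,y)}$ and $e^{d(x,y)}$. Let $(\mu_x)$ be a
Patterson--Sullivan density. This is a $\Gamma$-equivariant family of
nonzero finite measures on $\Lambda$, and we have \cite{Bourdon1,Roblin}
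\begin{equation}\label{conf}
\rho_y(a,b)=\rho_x(a,b)\sqrt{j_{x,y}(a)\,j_{x,y}(b)},
\qquad d\mu_y=j_{x,y}^{\,\delta}\,d\mu_x .
\end{equation}

The \emph{shadow} of $y$ from $x$ is
$\Sh(x,y)=\{a\in\Lambda:(x|a)_y\le3\}$. If $\xi\in\Sh(x,y)$, then
\eqref{hyp} shows that $(y|a)_x$ is within a bounded amount of
$\min\{d(x,y),(\xi|a)_x\}$. Hence
\begin{equation}\label{poisson}
j_{x,y}(a)\asymp\frac{r}{\max\{r,\rho_x(a,\xi)\}^2},
\qquad r=e^{-d(x,y)} .
\end{equation}

Suppose $y\in Z$. Then $\Lambda$ has $\rho_y$-diameter $1$. Given $x$, one
of the two ends of a line in $Z$ through $y$ is a point $\xi$ with
$(x|\xi)_y\le\log2$. By \eqref{hyp},
\begin{equation}\label{forward}
(x|p)_y\le\log4\quad\text{whenever}\quad(p|\xi)_y>\log4 .
\end{equation}
In particular $\Sh(x,y)$ contains $B_y(\xi,1/4)$.

We need a separated net in $Z$ that respects the symmetry. Elements of
$\Gamma$ may move points very little, so the net will be random. Choose
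points $q_1,q_2,\dots$ of $Z$, finitely many in the convex cocompact case,
whose orbits come within $1$ of every point of $Z$. Give the pairs
$(\gamma,i)$ independent uniform labels in $[0,1]$. Take the indices $i$ in
order, and for each $i$ take the pairs in order of increasing label. Keep
$(\gamma,i)$ if $\gamma q_i$ is at distance at least $10$ from all points
kept earlier. For fixed $i$ each pair conflicts with a bounded number of
others. Almost surely there is therefore no infinite chain of conflicts
with decreasing labels, and the rule makes sense. The kept points form a
$10$-separated set $N\subset Z$ that comes within $11$ of every point of
$Z$, and its law is $\Gamma$-invariant.

Let $w_i$ be the probability that $(1,i)$ is kept. We claim that
$\sum w_i<\infty$. Only the geometrically finite case needs an argument.
There, for some $0<r\le1$, the $r$-neighborhood of $Z$ has finite volume
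modulo $\Gamma$ \cite{Bowditch1}. The $r$-balls about net points are
disjoint and have volume bounded below. The expected volume that they
occupy in a fundamental domain is $\sum w_i\vol B(q_i,r)$, and the claim
follows.

For a $\Gamma$-invariant function $f(x,N)\ge0$ of a net point, put
$$\av{f}=\Big(\sum_i w_i\Big)^{-1}
\sum_i\mathbb{E}\big[f(q_i,N);\ (1,i)\text{ is kept}\big].$$
The \emph{density} of an invariant set of net points is the average of its
indicator function. The substitution $\gamma\mapsto\gamma^{-1}$ gives the
\emph{mass transport principle}: for an invariant function $f\ge0$ of two
net points,
\begin{equation}\label{transport}
\Big\langle\sum_{y\in N}f(x,y)\Big\rangle
=\Big\langle\sum_{y\in N}f(y,x)\Big\rangle ,
\end{equation}
the average being taken over $x$. This identity does the work of the
invariant measure for the geodesic flow in Thurston's argument.

For $x\in N$ and $\xi\in\Lambda$, let $x_\xi(t)$ be the point at distance
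$t$ along the ray from $x$ to $\xi$. Some $a\in\Lambda$ has
$(a|\xi)_x\le\log2$, so the ray stays within $3$ of the line from $a$ to
$\xi$. Hence there is a net point $y$ within $15$ of $x_\xi(t)$. We say that
such a $y$ lies \emph{at level $t$ above $\xi$}, as seen from $x$. It
satisfies $|d(x,y)-t|\le15$ and $(y|\xi)_x\ge t-15$. By \eqref{hyp}:
\begin{description}
\item[(S)] The points above which a given $y$ lies at level $t$, together
with $\Sh(x,y)$, form a set of $\rho_x$-diameter $\lesssim e^{-t}$.
\end{description}

\begin{proposition}[Growth at least one]\label{lower}
Let $x\in N$, $\xi\in\Lambda$ and $s\ge0$. The number of net points at
level $s$ above points of $B_x(\xi,1/8)$ is $\gtrsim e^s$.
\end{proposition}

\begin{proof}[Proof of \ref{lower}]
Since $\Lambda$ is connected and has diameter $1$, the $1$-Lipschitz
function $\rho_x(\xi,\cdot)$ takes every value in $[0,1/8)$. By (S), each
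net point accounts for a set of values of length $\lesssim e^{-s}$.
\end{proof}

The measures $\mu_y$ can be very uneven, so we record both the total mass
and the mass of the lightest direction:
$$M(y)=\mu_y(\Lambda),\qquad
m(y)=\inf_{\xi\in\Lambda}\mu_y\big(B_y(\xi,1/4)\big).$$
By \eqref{conf} and \eqref{forward}, for $y\in Z$,
\begin{equation}\label{shadow}
\mu_x(\Sh(x,y))\ge e^{-\delta d(x,y)}\,m(y).
\end{equation}

\begin{proposition}[Growth at most $\delta$]\label{upper}
Distinct net points whose distances from $x$ differ by at most $1$ have
disjoint shadows from $x$. For every $t\ge0$ and every invariant $f\ge0$,
$$\Big\langle\sum_{y\in N,\ |d(x,y)-t|\le15}\frac{m(x)}{M(y)}\,f(y)\Big\rangle
\lesssim e^{\delta t}\av{f}.$$
\end{proposition}

\begin{proof}[Proof of \ref{upper}]
If the shadows of $y$ and $y'$ meet, then \eqref{hyp} gives
$$(y|y')_x\ge\min\{d(x,y),d(x,y')\}-3-\log2 .$$
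So $d(y,y')<9$, and $y=y'$. By \eqref{shadow}, the sum of $m(y)$ over the
net points with $|d(x,y)-t|\le15$ is therefore $\lesssim e^{\delta t}M(x)$.
Multiply by $f(x)/M(x)$, average, and apply \eqref{transport}.
\end{proof}

\begin{proposition}[Light directions are rare]\label{light}
For $K\ge1$, the net points with $m(x)<M(x)/K$ have density
$\lesssim K^{-1/4}$.
\end{proposition}

\begin{proof}[Proof of \ref{light}]
Define $s$ by $e^{4(s+15)}=K/2$. We may assume $s\ge20$. Suppose that
$B=B_x(\xi,1/4)$ has $\mu_x(B)<M(x)/K$, and let $y$ lie at level $s$ above
a point $\zeta\in B_x(\xi,1/8)$. Since $\delta\le2$,
$$\mu_y(B)\le e^{2(s+15)}\frac{M(x)}K
=e^{-2(s+15)}\frac{M(x)}2\le\mu_y(\Lambda-B).$$
A point $b\in\Lambda-B$ has $(\zeta|b)_x\le\log8$, while
$(y|\zeta)_x\ge5$. So $(y|b)_x\le\log16<3$, that is, $b\in\Sh(y,x)$. Thus
$\Sh(y,x)$ carries at least half the mass of $\mu_y$.

By Proposition \ref{lower}, each such $x$ has $\gtrsim e^s$ partners $y$
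with this property and with $|d(x,y)-s|\le15$. By the disjointness of
shadows, each $y$ is a partner of a bounded number of points $x$. Now
\eqref{transport} bounds the density by a constant times $e^{-s}$.
\end{proof}

\section{Slow growth limits branching}\label{growth}

Let $S=\reals\cup\{\infty\}$ have the chordal metric
$$\chi(s,s')=\frac{|s-s'|}{\sqrt{1+s^2}\sqrt{1+s'^2}},$$
which makes it a round circle of diameter $1$. A point $w\in Z$ is
\emph{$(A,\eta)$-flat} if there is a map $\phi:\Lambda\to S$, not
necessarily continuous, whose image is $\eta$-dense and which satisfies
$$A^{-1}\rho_w(a,b)-\eta\ \le\ \chi(\phi a,\phi b)\ \le\ A\rho_w(a,b)+\eta$$
for all $a,b\in\Lambda$. When $A$ and $\eta$ are understood, a point of $Z$
is \emph{$D$-deep} if all points of $Z$ within distance $D$ of it are flat.

\begin{proposition}[Slow growth makes deep points]\label{deep}
There are universal constants $A\ge1$ and $p>0$ with the following
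property. For all $\eta,D>0$ there is $\epsilon=\epsilon(\eta,D)>0$ such
that if $\delta\le1+\epsilon$, the net points that are $D$-deep for
$(A,\eta)$ have density at least $p$.
\end{proposition}

It matters that $A$ and $p$ do not deteriorate as $\eta\to0$ and
$D\to\infty$.

\begin{proof}[Proof of \ref{deep}]
We will choose large numbers $\Omega$, $K'$ and $R$, in that order and
depending only on $\eta$ and $D$. We then put $\epsilon=1/R$, so that
$e^{\delta t}\asymp e^t$ for $0\le t\le R$. The symbol $C(\Omega)$ denotes
constants that depend only on $\Omega$.

By Proposition \ref{light} there is a universal $K$ such that the net
points with $m(x)\ge M(x)/K$ have density at least $3/4$. Call these points
\emph{balanced}. For an invariant set $\mathcal A$ of net points and $c>0$,
let $n(x;\mathcal A,c,t)$ be the number of $y\in\mathcal A$ with
$$|d(x,y)-t|\le15\quad\text{and}\quad M(y)\le cM(x)$$
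if $x$ is balanced, and let it be $0$ otherwise. Each point counted has
$m(x)/M(y)\ge1/(cK)$. So Proposition \ref{upper} gives
\begin{equation}\label{count}
\av{n(x;\mathcal A,c,t)}\lesssim c\,e^t\av{1_{\mathcal A}}
\qquad(0\le t\le R).
\end{equation}

\medskip
\emph{A Lipschitz graph in the limit set.}
Fix a balanced $x$, and write $\rho$ and $B$ for $\rho_x$ and $B_x$. Call
$\zeta\in\Lambda$ \emph{tame} if $\mu_x(B(\zeta,r))\le1000\,rM(x)$ for all
$r>0$. By the $5r$-covering lemma, the points that are not tame are covered
by open balls whose radii add up to at most $1/200$. Call these balls
\emph{exceptional}. If $\zeta$ is tame and $t\le R$, then \eqref{conf} and
\eqref{poisson} give
$$M(x_\zeta(t))\lesssim\sum_{k\ge0}e^{\delta(t-2k)}\,e^{k-t}M(x)
\lesssim M(x).$$
So every net point $y$ at a level $t\le R$ above a tame point has
$M(y)\le C_1M(x)$.

By \eqref{count} and Markov's inequality, we may discard a set of $x$ of
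density at most $1/4$ and assume that $n(x;N,C_1,R)\le C_2e^R$. By (S), the
tame points are then covered by at most $C_2e^R$ open balls of radius
$C_3e^{-R}$ with tame centers.

Let $a_0,a_1$ be the ends of a line in $Z$ through $x$, and put
$u=\rho(a_0,\cdot)$, so that $u(a_1)=1$. Since $\Lambda$ is connected, our
two families contain a chain of distinct balls $B_1,\dots,B_k$, each
meeting the next, with $a_0\in B_1$ and $a_1\in B_k$. Their radii $r_i$ have
universally bounded sum. For $0<v<1$, let $i(v)$ be the first index with
$\sup u(B_i)\ge v$, and let $\zeta(v)$ be the center of $B_{i(v)}$. That
ball also contains a point where $u<v$, so $|u(\zeta(v))-v|\le r_{i(v)}$.

The function $G(v)=2\sum_{i\le i(v)}r_i$ is nondecreasing and universally
bounded, and for $v<v'$ we have
$$\rho(\zeta(v),\zeta(v'))\le G(v')-G(v)+r_{i(v)} .$$
By the Hardy--Littlewood maximal inequality there is a universal $A_0\ge1$
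such that, for $v$ outside a set of measure $1/4$, we have
$|G(v')-G(v)|\le A_0|v'-v|$ for all $v'$. The values $v$ for which
$B_{i(v)}$ is exceptional have measure at most $1/100$. We obtain a set
$V\subset(0,1)$ of measure at least $1/2$ such that, for $v,v'\in V$, the
point $\zeta(v)$ is tame and
\begin{equation}\label{graph}
\begin{split}
|u(\zeta(v))-v|&\le C_3e^{-R},\\
\rho(\zeta(v),\zeta(v'))&\le A_0|v-v'|+C_3e^{-R}.
\end{split}
\end{equation}
Put $E=\zeta(V)$.

Consider the pairs $(v,t)$, where $v\in V$ and $t$ is an integer in
$[R/3,2R/3]$, and write $r=e^{-t}$. We take $R$ so large that
$C_3e^{-R}\le r/\Omega$ and $2\Omega r\le1$. The pair is \emph{good} if
\begin{description}
\item[(a)] every point of $[v-\Omega r,v+\Omega r]$ is within $r/\Omega$ of
$V$, and
\item[(b)] every point of $U=B(\zeta(v),\Omega r)$ is within $r/\Omega$ of
$E$.
\end{description}

\medskip
\emph{Good pairs give deep points.}
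Let $(v,t)$ be good, and let $y$ lie at level $t$ above $\zeta(v)$. We show
that $y$ is $D$-deep once $\Omega$ is large. Write $o(1)$ for a quantity
that tends to $0$ as $\Omega\to\infty$, at a rate depending only on $D$.

Let $w\in Z$ be within $D$ of $y$. Choose $\xi\in\Sh(x,w)$, and put
$r'=e^{-d(x,w)}$. The ratios $r'/r$, $r/r'$ and $\rho(\xi,\zeta(v))/r$ are
bounded in terms of $D$. In particular $\xi\in U$ for large $\Omega$. By
\eqref{conf} and \eqref{poisson},
$$\rho_w(a,b)\asymp\frac{r'\rho(a,b)}{k(a)k(b)},
\qquad k(a)=\max\{r',\rho(a,\xi)\}.$$
Define $\phi(a)=(u(a)-u(\xi))/r'$ for $a\in U$, and $\phi(a)=\infty$
otherwise.

For $a,b\in U$, condition (b) and \eqref{graph} give
$$|\phi a-\phi b|\le\rho(a,b)/r'\le A_0|\phi a-\phi b|+o(1).$$
Taking $b=\xi$, we find $k(a)/r'\asymp\sqrt{1+(\phi a)^2}$ on $U$. Hence
$$\chi(\phi a,\phi b)\lesssim\rho_w(a,b)\lesssim\chi(\phi a,\phi b)+o(1)
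\qquad(a,b\in U).$$
Now let $b\notin U$, so that $k(b)\ge\Omega r/2$. If
$k(a)\le\Omega r/4$, then $a\in U$ and $\rho(a,b)\asymp k(b)$, so
$$\rho_w(a,b)\asymp r'/k(a)\asymp\chi(\phi a,\infty).$$
If $k(a)>\Omega r/4$, then $\rho_w(a,b)$ and $\chi(\phi a,\infty)$ are both
$o(1)$.

Finally, if $v'\in V$ and $|v'-v|\le\Omega r/(2A_0)$, then
$\zeta(v')\in U$, and its image is $(v'-u(\xi))/r'+o(1)$. By (a), these
images are $o(1)$-dense in an interval about $0$ whose radius tends to
infinity with $\Omega$. So they are $o(1)$-dense in $S$. Thus $w$ is
$(A,o(1))$-flat for a universal $A$. Fix $\Omega$ so that the error is less
than $\eta$.

\medskip
\emph{Many pairs are good.}
Measure sets of pairs by Lebesgue measure in $v$ and counting measure in
$t$. For large $R$ the total measure is at least $R/7$.

Let $H_t$ be the set of real numbers whose distance from $V$ lies in
$[r/(2\Omega),2\Omega r]$. If (a) fails at $(v,t)$, then $H_t$ fills at
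least the fraction $1/(4\Omega^2)$ of $[v-2\Omega r,v+2\Omega r]$. By
Fubini's theorem, these $v$ have measure at most $4\Omega^2|H_t|$. The sets
$H_t$ lie in $[-1,2]$ and overlap at most $C(\Omega)$ times. So the pairs
at which (a) fails have measure at most $C(\Omega)$.

If (b) fails at $(v,t)$, choose $\xi\in U$ at distance more than $r/\Omega$
from $E$, and a net point $z$ at level $t+T$ above $\xi$. Here
$T=T(\Omega)$ is chosen, using (S), so that
$\Sh(x,z)\subset B(\xi,r/(2\Omega))$. Let $W$ be the set of net points
chosen in this way. For large $R$ they are all within distance $R$ of $x$.
We make three observations.

First, a given $z$ arises from at most $31$ values of $t$. For each of
them, by \eqref{graph}, it arises from a set of $v$ of measure
$\lesssim\Omega r$. So the pairs at which (b) fails have measure at most
$$C(\Omega)\sum_{z\in W}e^{-d(x,z)} .$$

Second, all points of $\Sh(x,z)$ are at distance between $r/(2\Omega)$ and
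$2\Omega r$ from $E$. The distance of a point from $E$ therefore determines
$d(x,z)$, up to an error $C(\Omega)$, for every $z\in W$ whose shadow
contains that point. By Proposition \ref{upper}, these shadows overlap at
most $C(\Omega)$ times. By \eqref{shadow},
$$\sum_{z\in W}e^{-d(x,z)}m(z)\le C(\Omega)M(x).$$

Third, $z$ is within $C(\Omega)$ of $x_{\zeta(v)}(t)$, and $\zeta(v)$ is
tame. So $M(z)\le c_\Omega M(x)$, where $c_\Omega$ depends only on
$\Omega$.

By the second observation, the points $z\in W$ with $m(z)\ge M(x)/K'^2$
contribute at most $C(\Omega)K'^2$ to $\sum e^{-d(x,z)}$. Any other point of
$W$ either has $M(z)\le M(x)/K'$ or belongs to the set
$\mathcal L=\{m<M/K'\}$. The contribution of these points is $\lesssim q(x)$,
where
$$q(x)=\sum_{t=0}^{\lfloor R\rfloor}e^{-t}
\big(n(x;N,1/K',t)+n(x;\mathcal L,c_\Omega,t)\big).$$
Altogether, the pairs that are not good have measure at most
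\begin{equation}\label{bad}
C(\Omega)\big(1+K'^2+q(x)\big).
\end{equation}

By \eqref{count} and Proposition \ref{light},
$$\av{q}\lesssim R\,\big(1/K'+c_\Omega K'^{-1/4}\big).$$
Choose $K'$ so large that $C(\Omega)\av q\le R/200$, with the constant of
\eqref{bad}. After discarding another set of $x$ of density at most $1/4$,
we have $C(\Omega)q(x)\le R/50$. Then choose $R$ so large that
$C(\Omega)(1+K'^2)\le R/50$. For a set of balanced $x$ of density at least
$1/4$, the good pairs now have measure at least $R/10$.

\medskip
\emph{Counting the deep points.}
Let $\mathcal D$ be the set of $D$-deep net points. Each good pair $(v,t)$
gives a point $y\in\mathcal D$ at level $t$ above $\zeta(v)$, and
$M(y)\le C_1M(x)$. By (S) and \eqref{graph}, for fixed $t$ a given $y$
arises from a set of $v$ of measure $\lesssim e^{-t}$. So
$$\sum_{R/3\le t\le2R/3}e^{-t}\,n(x;\mathcal D,C_1,t)\gtrsim R$$
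on a set of $x$ of density at least $1/4$. By \eqref{count}, the average of
the left side is $\lesssim R\av{1_{\mathcal D}}$. Hence
$\av{1_{\mathcal D}}$ is bounded below by a universal constant $p$.
\end{proof}

\section{Flat regions and cut pairs}\label{flat}

In a hyperbolic polygon, almost none of the area is far from the boundary.
We need the corresponding fact for the flat part of the hull, and the
absence of cut pairs is what makes that part behave like a union of
polygons. The measures $\mu_x$ play no role in this section.

\begin{proposition}[Flat lines separate]\label{separate}
For each $A\ge1$ there is $\eta_1>0$ with the following property. If
$\eta\le\eta_1$ and every point of the line joining $a,b\in\Lambda$ is
$(A,\eta)$-flat, then $\{a,b\}$ is a cut pair.
\end{proposition}

\begin{proof}[Proof of \ref{separate}]
Parametrize the line by arc length from $a$ to $b$. For integers $t$, let
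$\rho_t$ and $\phi_t$ be the visual metric and the map to $S$ at time $t$.
Then $\rho_t(a,b)=1$, and consecutive metrics differ by a factor of at most
$e$. By \eqref{conf} there is a continuous function $\tau$ on
$\Lambda-\{a,b\}$ with
$$\rho_t(\zeta,a)/\rho_t(\zeta,b)=e^{\tau(\zeta)-t}.$$
Put $h_t(\zeta)=\min\{\rho_t(\zeta,a),\rho_t(\zeta,b)\}$, so that
$$\big(1+e^{|\tau(\zeta)-t|}\big)^{-1}\le h_t(\zeta)\le e^{-|\tau(\zeta)-t|}.$$
Define
$$H=2+\log(8A^2),\qquad\kappa=\frac1{1+e^H},\qquad
\lambda=\frac{\kappa}{4eA^2}.$$
The open sets $U_t=\{|\tau-t|<H\}$ cover $\Lambda-\{a,b\}$, and
$h_t\ge\kappa$ on $U_t$. Throughout the proof, $\eta$ is assumed small in
terms of $A$.

The points $\phi_ta$ and $\phi_tb$ are at least $1/(2A)$ apart, and they cut
$S$ into two open arcs. If $h_t(\zeta)\ge\lambda$, then $\phi_t\zeta$ is at
least $h_t(\zeta)/(2A)$ from both ends of these arcs. Call the arc that
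contains it the \emph{$t$-side} of $\zeta$. If $\zeta$ and $\zeta'$ both
have $h_t\ge\lambda$ and lie on different $t$-sides, then their images are
at least $\lambda/(2A)$ apart, so
\begin{equation}\label{sides}
\rho_t(\zeta,\zeta')\ge\lambda/(4A^2).
\end{equation}
A point whose image is within $\eta$ of the midpoint of either arc has
$h_t\ge1/(8A^2)$. Hence both $t$-sides occur in $U_{t-1}\cap U_t\cap U_{t+1}$.

Let $|t-t'|=1$, and suppose that $\zeta,\zeta'\in U_t\cap U_{t'}$ are on
the same $t$-side. The subarc of that side from $\phi_t\zeta$ to
$\phi_t\zeta'$ stays at least $\kappa/(2A)$ from $\phi_ta$ and $\phi_tb$.
Since the image of $\phi_t$ is $\eta$-dense, we can follow this subarc by a
chain of points of $\Lambda$ from $\zeta$ to $\zeta'$, on which
$h_t\ge\kappa/(4A^2)$ and whose steps have $\rho_t$-length at most
$4A\eta$. On this chain $h_{t'}\ge\lambda$, and the steps have
$\rho_{t'}$-length at most $4eA\eta$. By \eqref{sides}, $\zeta$ and $\zeta'$
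are on the same $t'$-side.

So the $t$-sides and the $(t+1)$-sides divide $U_t\cap U_{t+1}$ into the
same two nonempty sets. We can therefore label the sides $+$ and $-$ for
all $t$, consistently on these overlaps. Each point lies in $U_t$ for an
interval of integers $t$, so it receives a single label. The label is
locally constant on $\Lambda-\{a,b\}$ by \eqref{sides}, and it takes both
values.
\end{proof}

\begin{proposition}[Deep points are rare]\label{rare}
For all $A\ge1$ and $p>0$ there are $\eta,D>0$, depending only on $A$ and
$p$, with the following property. If $\Lambda$ has no cut pair, the net
points that are $D$-deep for $(A,\eta)$ have density less than $p$.
\end{proposition}

\begin{proof}[Proof of \ref{rare}]
Let $\ell$ be a large number, to be chosen below. Put $s=10\ell$, $D=4s$,
and
$$\eta=\min\{\eta_1,\ e^{-s-15}/(8A)\}.$$
A \emph{route} is a sequence of $2s$-deep net points $x_i$ with
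$$|d(x_i,x_{i+1})-s|\le15,\qquad(x_{i-1}|x_{i+1})_{x_i}\le\ell .$$

There is no bi-infinite route. For large $\ell$, the local-to-global
principle for broken geodesics \cite[Chapter 5]{GH} shows that such a route
would converge to two distinct points of $\Lambda$, with every $x_i$ within
$\ell+O(1)$ of the line joining them. Each point of the line would be
within $2s$ of some $x_i$, and hence flat. Proposition \ref{separate} would
then give a cut pair.

For a $2s$-deep net point $y$, let $h(y)\le\infty$ be the supremum of the
numbers of steps of routes starting at $y$. Since $N$ is locally finite,
the supremum is attained, by an infinite route if necessary. Call a route
that attains it \emph{longest}. Say that $y$ \emph{points to} a net point
$x$ if $h(y)\ge1$, $|d(x,y)-s|\le15$, and
$$(x|y')_y>\ell\quad\text{for every longest route }y,y',\dots$$

We claim that $\gtrsim e^s$ net points point to each $D$-deep net point
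$x$. All net points at level $s$ from $x$ are $2s$-deep, so $h(x)\ge1$. Let
$x,x',\dots$ be a longest route. Choose $\xi\in\Lambda$ with
$(x'|\xi)_x\le\log2$. By Proposition \ref{lower} there are $\gtrsim e^s$
net points $y$ at level $s$ above $B_x(\xi,1/8)$. Each has
$(y|\xi)_x>\log4$, so $(y|x')_x\le\log4$ as in \eqref{forward}. Thus
$y,x,x',\dots$ is a route, and $h(y)\ge h(x)+1$.

Suppose that some longest route $y,y',\dots$ has $(x|y')_y\le\ell$. Then
$x,y,y',\dots$ is a route as well. If $h(x)$ is finite, this gives
$h(x)\ge h(y)+1$, which is absurd. If $h(x)$ is infinite, then so is
$h(y)$, and $\dots,x',x,y,y',\dots$ is a bi-infinite route. So $y$ points to
$x$, and the claim is proved.

Next we claim that a net point $y$ points to $\lesssim A^2e^{s-\ell}$ net
points. Fix one longest route $y,y',\dots$. For each $x$ to which $y$
points, use \eqref{forward} to choose $\xi_x\in\Lambda$ with
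$B_x(\xi_x,1/4)\subset\Sh(y,x)$. Then $(\xi_x|x)_y\ge s-18>\ell$ and
$(x|y')_y>\ell$. By \eqref{hyp}, the points $\xi_x$ lie in a set of
$\rho_y$-diameter $\lesssim e^{-\ell}$.

Divide the points $x$ into $30$ classes, within each of which $d(y,x)$
varies by at most $1$. Distinct points $x,z$ of one class have disjoint
shadows from $y$. So $\rho_x(\xi_x,\xi_z)\ge1/4$, and
$\rho_y(\xi_x,\xi_z)\ge e^{-s-15}/4$. The point $y$ is flat. Its map to $S$
sends the points $\xi_x$ of one class to points that are
$\gtrsim e^{-s}/A$ apart and lie in a set of diameter
$\lesssim Ae^{-\ell}$. This proves the second claim.

By \eqref{transport} and the two claims, the $D$-deep points have density
$\lesssim A^2e^{-\ell}$. This is less than $p$ when $\ell$ is large.
\end{proof}

\section{Proof that there is a gap}

It remains to compare the two density estimates. We recall what is to be
proved.

\begin{maintheorem}
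There is a universal constant $\epsilon_0>0$ with the following property.
Let $\Gamma$ be a non-elementary group that is convex cocompact on a proper
$\CAT$ space, or geometrically finite on a pinched Hadamard manifold of
curvature at most $-1$. If $\Lambda$ is connected and has no cut pair, then
$\delta\ge 1+\epsilon_0$.
\end{maintheorem}

\begin{proof}[Proof of \ref{gap}]
Take the universal constants $A$ and $p$ of Proposition \ref{deep}. Let
$\eta$ and $D$ be the numbers that Proposition \ref{rare} assigns to them,
and put $\epsilon_0=\min\{1,\epsilon(\eta,D)\}$. If $\delta<1+\epsilon_0$,
the $D$-deep net points have density at least $p$ by Proposition
\ref{deep}, and density less than $p$ by Proposition \ref{rare}.
\end{proof}

\begin{proof}[Proof of \ref{split}]
The group $\Gamma$ is hyperbolic, and $\Lambda$ is its boundary. If
$\Lambda$ is disconnected, then $\Gamma$ splits over a finite subgroup by
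Stallings' theorem. Otherwise $\Lambda$ has a cut pair, by Theorem
\ref{gap}. Bowditch \cite{Bowditch2} proved that a one-ended hyperbolic
group whose boundary has a cut pair splits over a two-ended subgroup or is
virtually a closed surface group. This gives the first assertion.

Now let $\Gamma$ be torsion-free. By the strong accessibility theorem of
Louder and Touikan \cite{LT} (see also \cite[\S1]{CM}), finitely many
rounds of splitting over trivial or cyclic subgroups reduce $\Gamma$ to
groups that are free, are surface groups, or have no such splitting. All
the vertex groups that occur are quasiconvex \cite{Bowditch2}. They
therefore act convex cocompactly on the same space, with exponent at most
$\delta$. By the first assertion, every nontrivial terminal group is free
or is virtually a closed surface group, so it has conformal dimension at
most $1$.

Carrasco and Mackay \cite[Theorem 1.1]{CM} proved that when a hyperbolic
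group splits over elementary subgroups, its (Ahlfors regular) conformal
dimension is at most the maximum of $1$ and the conformal dimensions of the
vertex groups. Induction on the number of rounds finishes the proof.
\end{proof}

\begin{proof}[Proof of \ref{notapproached}]
For $k\ge5$, let $\Gamma_k$ be a cocompact lattice in the building made of
regular right-angled hyperbolic $k$-gons, with three along each edge. This
building is $\CAT$. Its boundary is a Menger curve, of conformal dimension
$$1+\frac{\log2}{\operatorname{arccosh}\big((k-2)/2\big)}$$
by \cite{Bourdon2}. For large $k$ this is less than $1+\epsilon_0$. The
limit set of any convex cocompact action of $\Gamma_k$ on a proper $\CAT$
space is again a Menger curve, which has no cut pair. By Theorem \ref{gap},
every such action has $\delta\ge1+\epsilon_0$.
\end{proof}

\end{document}
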